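\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{remark}
\newtheorem{pg}[subsection]{}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}

\title{Chow motives of derived equivalent threefolds}
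\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Orlov conjectured that derived equivalent smooth projective varieties have isomorphic Chow motives with rational coefficients. We prove the conjecture for all complex threefolds that are not Calabi--Yau. Modulo homological equivalence we prove it for all complex threefolds. We also show that the rational Chow group of zero-cycles is a derived invariant of $n$-folds of Kodaira dimension at least $n-2$.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix smooth projective complex varieties $X$ and $Y$ of dimension $n$ and an equivalence $\Phi\colon D(X)\to D(Y)$ with kernel $P\in D(X\times Y)$. The Mukai vector of $P$ is an invertible correspondence, but it has components of several dimensions. It therefore identifies the rational Chow motives $M(X)$ and $M(Y)$ only after Tate twists have been forgotten. Orlov conjectured that $M(X)$ and $M(Y)$ are nevertheless isomorphic \cite[Conjecture 1]{Orlov}. This article is about $n=3$, the first dimension in which the conjecture is open.

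The conjecture holds for surfaces, by Huybrechts \cite{HuyK3} and Fu and Vial \cite[1.1]{FV}, and when the support of $P$ has dimension $n$ \cite[Theorem 1]{Orlov}. Fu and Vial also proved it for threefolds with representable $\CH_0$ \cite[1.6]{FV}. For general threefolds only cohomological consequences have been established: Popa and Schnell \cite{PS} showed that the Hodge numbers agree, and Achter, Casalaina-Martin, and Vial \cite{ACV} treated Hodge structures and the coniveau filtration. The difficulty in going further is that the motive of a threefold is not known to decompose by weights or to cancel from direct sums. Moreover, Orlov's candidate for the isomorphism, the middle component of the Mukai vector of $P$ twisted by suitable line bundles, was recently shown by Ma, Tu, and Yang \cite{MTY} to fail in dimension three.

We call a threefold \emph{Calabi--Yau} if $K_X\equiv 0$ and $H^1(X,\cO_X)=0$, where $\equiv$ denotes numerical equivalence.

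\begin{thm}\label{T:main}
Let $X$ and $Y$ be derived equivalent smooth projective complex threefolds.

(a) If $X$ is not Calabi--Yau then the rational Chow motives $M(X)$ and $M(Y)$ are isomorphic.

(b) In all cases the homological motives of $X$ and $Y$ are isomorphic.
\end{thm}

\begin{remark}
(i) Statement (a) covers every threefold that is uniruled, irregular, not minimal, or of positive Kodaira dimension. It gives $\CH_i(X)_\Q\simeq \CH_i(Y)_\Q$ for each $i$. No finite-dimensionality or standard conjecture is assumed.

(ii) We do not settle the conjecture for Chow motives of Calabi--Yau threefolds. In \ref{P:CY} we prove it under each of three additional hypotheses, one of which is predicted to hold always by the Bloch--Beilinson conjectures.
\end{remark}

\begin{pg}[The support of the kernel]\label{P:def}
Most cases of \ref{T:main} come from two results that are valid in every dimension. Let $\Sigma\subset X\times Y$ be the support of $P$, and let $B$ be a smooth connected variety. We say that $P$ is \emph{supported over $B$} if there are dense open subsets $X^\circ\subset X$ and $Y^\circ\subset Y$ and smooth projective morphisms with connected fibers
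$$
f\colon X^\circ\to B,\qquad g\colon Y^\circ\to B
$$
such that, as sets,
\begin{equation}\label{E:support}
\Sigma\cap (X^\circ\times Y)=\Sigma\cap (X\times Y^\circ)\subset X^\circ\times_BY^\circ .
\end{equation}
This condition is preserved when $B$ is replaced by a dense open subset.
\end{pg}

\begin{thm}\label{T:fibration}
The kernel $P$ is supported over some $B$ in such a way that $K_X$ is numerically trivial on every fiber of $f$.
\end{thm}

\begin{thm}\label{T:corr}
Suppose that $P$ is supported over $B$ with $\dim B\geq n-2$. Then there are classes $\alpha\in \CH_n(X\times Y)_\Q$ and $\beta\in \CH_n(Y\times X)_\Q$, and closed subsets $D\subsetneq X$ and $D'\subsetneq Y$, such that $\beta\circ\alpha-\Delta_X$ is supported on $D\times D$ and $\alpha\circ\beta-\Delta_Y$ is supported on $D'\times D'$.
\end{thm}

\begin{cor}\label{C:CH0}
If $K_X$ or $-K_X$ has Iitaka dimension at least $n-2$ then $\CH_0(X)_\Q\simeq \CH_0(Y)_\Q$.
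\end{cor}

\begin{remark}
(i) The comparison of $K_X$ and $K_Y$ along $\Sigma$ goes back to Kawamata \cite{Kawamata}. Toda \cite{Toda} and Lieblich and Olsson \cite{LO} study kernels relative to the canonical fibration, and \cite{LO} descends the complex $P$ itself to the fiber product over a dense open subset of the base. We need to descend only its class in $K$-theory, but we need a fibration that exists without pluricanonical forms. It is provided by Campana's quotient.

(ii) For $n=3$ the error terms in \ref{T:corr} are divisors on products of surfaces. Such cycles factor through motives of curves, and motives of curves can be cancelled. This is how we avoid any assumption on the rest of $M(X)$.
\end{remark}

\begin{pg}
Section \ref{S:curves} contains the cancellation argument. In section \ref{S:fibration} we prove \ref{T:fibration}, \ref{T:corr}, and \ref{C:CH0}, and deduce \ref{T:main} when $K_X\not\equiv 0$. Section \ref{S:trivial} treats the case $K_X\equiv 0$. There the irregular threefolds are handled with Rouquier's isomorphism, and we end with the Calabi--Yau case.
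\end{pg}

\subsection{Conventions}\label{SS:conv}
From now on Chow groups and motives have rational coefficients. The ground field is $\C$ unless another is specified. Motives are covariant, with
$$
\Hom(M(V)(i),M(W))=\CH_{\dim V+i}(V\times W),
$$
so that $M(\mathbf{P}^1)=\one\oplus\one(1)$. An \emph{ungraded morphism} $a\colon M\to N$ is a finite sum of morphisms $a_i\colon M(i)\to N$. The inverse of $\Phi$ has kernel $Q=P^\vee\otimes \mathrm{pr}_X^*\omega_X[n]$, with the factors exchanged, and $Q$ has the same support as $P$. By Grothendieck--Riemann--Roch the Mukai vectors $v(P)=\ch(P)\sqrt{\td(X\times Y)}$ and $v(Q)$ are mutually inverse ungraded morphisms \cite{Orlov}. All functors are derived.

\section{Cancellation of motives of curves}\label{S:curves}

\begin{pg}\label{P:small}
For an abelian variety $A$ let $h_1(A)$ be the weight one summand of $M(A)$. We have $\Hom(h_1(A),h_1(A'))=\Hom(A,A')\otimes\Q$, and the motive of a curve with Jacobian $J$ is $\one\oplus h_1(J)\oplus\one(1)$ \cite[4.3]{Andre}.

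Call a motive \emph{small} if it is a finite direct sum of motives $\one(i)$ and $h_1(A)(i)$. By Poincar\'e reducibility a small motive is a finite sum of objects whose endomorphism rings are division algebras. The Krull--Schmidt theorem then shows that a direct summand of a small motive is small. Since $H_1(A,\Q)$ determines $A$ up to isogeny, a small motive is determined up to isomorphism by its Betti realization, viewed as a graded rational Hodge structure.

A morphism is \emph{negligible} if it factors through a small motive. The negligible morphisms form a two-sided ideal. We say that two motives are \emph{isomorphic modulo curves} if they become isomorphic in the quotient by this ideal.
\end{pg}

\begin{prop}\label{P:cancel}
Let $M$ and $N$ be motives that are isomorphic modulo curves and whose Betti realizations are isomorphic as graded Hodge structures. Then $M\simeq N$.
\end{prop}

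\begin{proof}
Let $\alpha\colon M\to N$ and $\beta\colon N\to M$ be inverse modulo curves. Write $\id_M-\beta\alpha=vu$, where $u\colon M\to S$, $v\colon S\to M$, and $S$ is small. The morphism $(\alpha,u)\colon M\to N\oplus S$ has the left inverse $(\beta,v)$, so
$$
N\oplus S\simeq M\oplus S'
$$
for some motive $S'$. Since $(\alpha,u)$ is an isomorphism modulo curves, the identity of $S'$ is negligible. Thus $S'$ is a summand of a small motive and is itself small. Polarizable Hodge structures form a semisimple category, so $S$ and $S'$ have isomorphic realizations, and therefore $S\simeq S'$.

It remains to cancel the summands of $S$ one at a time. Let $T$ be a motive for which $\End(T)$ is a division algebra, and let $(\varphi_{ij})\colon M\oplus T\to N\oplus T$ be an isomorphism with inverse $(\psi_{ij})$. If $\varphi_{22}=0$ then $\psi_{21}\varphi_{12}=\id_T$, and composing with the automorphism
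$\left(\begin{smallmatrix}1&0\\ \psi_{21}&1\end{smallmatrix}\right)$
of $N\oplus T$ replaces $\varphi_{22}$ by $\id_T$. So we may assume that $\varphi_{22}$ is invertible. Then $\varphi_{11}-\varphi_{12}\varphi_{22}^{-1}\varphi_{21}$ is an isomorphism $M\to N$.
\end{proof}

\begin{lem}\label{L:negligible}
Let $V$ and $W$ be smooth projective varieties, and let $Z$ be an $m$-cycle supported on $D\times D'$, where $D\subset V$ and $D'\subset W$ are closed subsets with
$$
\dim D+\dim D'\leq m+1.
$$
Then the morphism of motives defined by $Z$ is negligible.
\end{lem}

\begin{proof}
We may assume that $Z$ is a subvariety and that $D$ and $D'$ are its images. Choose resolutions $u\colon \widetilde D\to D$ and $v\colon \widetilde D'\to D'$. The map $u\times v$ is an isomorphism over the generic point of $Z$. If $\widetilde Z$ is the strict transform then $Z=v_*\circ\widetilde Z\circ u^*$ as correspondences. We may therefore assume that $Z$ has codimension at most one in $V\times W$.

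An exterior product of a cycle on $V$ and a cycle on $W$ factors through a motive $\one(i)$. This settles codimension zero. In codimension one, the quotient of $\CH^1(V\times W)$ by the exterior products is $\Hom(\Alb V,\Pic^0W)\otimes\Q$, so we may assume $\Alb V\neq 0$. Choose a smooth curve $j\colon C\to V$ such that $\Alb C\to \Alb V$ is surjective. This surjection has a section up to isogeny, and the section is induced by a class $\sigma\in\CH^1(V\times C)$. The divisor classes $Z$ and $Z\circ j_*\circ\sigma$ induce the same homomorphism $\Alb V\to\Pic^0W$, so they differ by exterior products. The second of them factors through a twist of $M(C)$.
\end{proof}

The next lemma is known (see \cite{ACV}). We include the short argument.

\begin{lem}\label{L:Hodge}
If $X$ and $Y$ are derived equivalent threefolds then $H^i(X,\Q)\simeq H^i(Y,\Q)$ as Hodge structures for all $i$.
\end{lem}

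\begin{proof}
The correspondence $v(P)$ identifies the Hodge structures $\bigoplus_iH^{2i}(i)$ of $X$ and $Y$, and likewise the Hodge structures $\bigoplus_iH^{2i+1}(i)$. By the hard Lefschetz theorem these are $\Q^{\oplus 2}\oplus H^2(1)^{\oplus 2}$ and $(H^1)^{\oplus 2}\oplus H^3(1)$. The abelian varieties $\Pic^0X$ and $\Pic^0Y$ are isogenous \cite[Theorem A]{PS}, so $H^1(X,\Q)\simeq H^1(Y,\Q)$. The lemma follows by semisimplicity.
\end{proof}

\begin{cor}\label{C:criterion}
Let $X$ and $Y$ be derived equivalent threefolds. If there are classes $\alpha$ and $\beta$ as in the conclusion of \ref{T:corr} then $M(X)\simeq M(Y)$.
\end{cor}

\begin{proof}
The error terms are $3$-cycles on $D\times D$ and $D'\times D'$, where $D$ and $D'$ have dimension at most $2$. They are negligible by \ref{L:negligible}. Now apply \ref{P:cancel} and \ref{L:Hodge}.
\end{proof}

\section{The fibration defined by a kernel}\label{S:fibration}

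In this section $n$ is arbitrary until \ref{SS:nontrivial}.

\subsection{Proof of \ref{T:fibration}}
Let $p\colon\Sigma\to X$ and $q\colon\Sigma\to Y$ be the projections. We use two standard facts \cite[6.4, 6.9, 6.11]{HuyFM}. First, $p$ and $q$ are surjective with connected fibers. Second,
\begin{equation}\label{E:degree}
\deg(p^*K_X|_C)=\deg(q^*K_Y|_C)\quad\text{for every complete curve } C\subset\Sigma .
\end{equation}

The connected closed sets $\Sigma_y=p(q^{-1}(y))$, for $y\in Y$, cover $X$. Call two points of $X$ \emph{equivalent} if they can be joined by a connected chain of such sets. We apply the following theorem of Campana \cite[Th\'eor\`eme 1]{Campana}, in the form given by Koll\'ar \cite[IV.4.16]{Kollar}.

\begin{thm}[Campana]\label{T:Campana}
Let $X$ be a normal projective variety covered by a proper family of connected closed subsets, and consider the equivalence relation given by connected chains of members of the family. Then there is a dense open subset $X^\circ\subset X$ and a proper surjective morphism $f\colon X^\circ\to B$ each of whose fibers is an equivalence class in $X$.
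\end{thm}

\begin{pg}
Take $f$ as in \ref{T:Campana}. Its fibers are connected. Each $\Sigma_y$ is either contained in a fiber of $f$ or disjoint from $X^\circ$. Hence the open set
$$
Y^\circ=Y\setminus q(p^{-1}(X\setminus X^\circ))
$$
satisfies $q^{-1}(Y^\circ)=p^{-1}(X^\circ)$. Call this set $\Sigma^\circ$, and give it the reduced structure.

The map $f\circ p$ is constant on the fibers of the proper surjection $\Sigma^\circ\to Y^\circ$. The image of $(q,f\circ p)\colon\Sigma^\circ\to Y^\circ\times B$ is therefore closed, and it is proper and bijective over $Y^\circ$. Since $Y^\circ$ is normal and the characteristic is zero, this image is the graph of a morphism $g\colon Y^\circ\to B$. The morphism $g$ is proper because $\Sigma^\circ\to B$ is proper and $\Sigma^\circ\to Y^\circ$ is surjective. Its fibers $q(p^{-1}(f^{-1}(b)))$ are connected. Condition \eqref{E:support} holds by construction. After shrinking $B$ we may assume that $B$, $f$, and $g$ are smooth. The morphisms $f$ and $g$ are projective because they are proper with quasi-projective source.
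\end{pg}

\begin{pg}
It remains to show that $K_X$ is numerically trivial on a fiber $F$ of $f$. Suppose $W\subset X$ is closed and $K_X$ has degree zero on all curves in $W$. Every curve in $q(p^{-1}(W))$ is the image of a curve in $p^{-1}(W)$, so $K_Y$ has degree zero on it by \eqref{E:degree}. The same holds with $X$ and $Y$ exchanged.

Now fix $x\in F$ and set
$$
W_0=\{x\},\qquad W_{k+1}=p(q^{-1}(q(p^{-1}(W_k)))).
$$
By induction $K_X$ has degree zero on all curves in each closed set $W_k$. The union of the $W_k$ is the equivalence class $F$. Since $F$ is irreducible and $\C$ is uncountable, $F=W_k$ for some $k$. This proves \ref{T:fibration}. \qed
\end{pg}

\subsection{The generic fibers}
Suppose that $P$ is supported over $B$. Let $K=\C(B)$, and let $F$ and $F'$ be the generic fibers of $f$ and $g$. They are smooth, projective, and geometrically connected over $K$, of dimension $d=n-\dim B$.

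\begin{prop}\label{P:generic}
There is an ungraded isomorphism $M(F)\to M(F')$ of motives over $K$.
\end{prop}

\begin{proof}
Consider the smooth closed subvarieties
$$
Z=X^\circ\times_BY^\circ,\qquad Z'=Y^\circ\times_BX^\circ,\qquad Z''=X^\circ\times_BX^\circ
$$
of $X^\circ\times Y^\circ$, $Y^\circ\times X^\circ$, and $X^\circ\times X^\circ$. Write $i$ for each of the three inclusions. By d\'evissage, $i_*$ identifies $K_0(Z)$ with the Grothendieck group of bounded coherent complexes on $X^\circ\times Y^\circ$ whose cohomology is set-theoretically supported on $Z$. The same holds for $Z'$ and $Z''$. By \eqref{E:support} the restrictions $P^\circ$ and $Q^\circ$ of $P$ and $Q$ are supported on $Z$ and $Z'$. We can therefore write
$$
[P^\circ]=i_*\xi,\qquad [Q^\circ]=i_*\eta,\qquad \xi\in K_0(Z),\quad \eta\in K_0(Z').
$$

Convolution over $Y^\circ$ takes a pair of complexes supported on $Z$ and $Z'$ to a bounded coherent complex supported on $Z''$, because $g$ is proper. It is exact in each variable, so it induces a pairing $*$ on the Grothendieck groups with supports. The subvarieties $Z\times X^\circ$ and $X^\circ\times Z'$ of $X^\circ\times Y^\circ\times X^\circ$ meet transversally in $X^\circ\times_BY^\circ\times_BX^\circ$. Base change and the projection formula then give
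$$
i_*\eta * i_*\xi=i_*(\eta *_B\xi),
$$
where $*_B$ is convolution relative to $B$.

By \eqref{E:support}, the convolution of $P^\circ$ and $Q^\circ$ is the restriction to $X^\circ\times X^\circ$ of the convolution of $P$ and $Q$. It is thus the structure sheaf of the diagonal, and so $\eta*_B\xi=[\cO_\Delta]$ in $K_0(Z'')$. In the same way $\xi*_B\eta=[\cO_\Delta]$. Restrict to the generic point of $B$. By Grothendieck--Riemann--Roch the Mukai vectors of $\xi_K$ and $\eta_K$ are mutually inverse ungraded morphisms.
\end{proof}

The following lemma is what the arguments of Huybrechts \cite{HuyK3} and Fu and Vial \cite[1.2]{FV} prove. Since they state it only for derived equivalences, we give the details.

\begin{lem}\label{L:surfaces}
Let $F$ and $F'$ be smooth projective geometrically connected varieties of dimension $d\leq 2$ over a field $K$ of characteristic zero. If there is an ungraded isomorphism $a\colon M(F)\to M(F')$ then $M(F)\simeq M(F')$.
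\end{lem}

\begin{proof}
Suppose that $d=2$. Kahn, Murre, and Pedrini \cite[7.2, 7.4]{KMP} construct a decomposition
$$
M(F)=\one\oplus h_1(A)\oplus N(1)\oplus t(F)\oplus h_1(A)(1)\oplus\one(2),
$$
where $A=\Alb F$ and $N$ is an Artin motive. They also prove that
$$
\Hom(t(F),t(F'))=\CH_2(F\times F')/J,
$$
compatibly with composition, where $J$ is spanned by the subvarieties that fail to dominate one of the factors.

Let $b$ be the inverse of $a$, so that $\Delta_F=\sum_ib_{-i}\circ a_i$. For $i\neq 0$, one of $a_i$ and $b_{-i}$ is a cycle of dimension at most one, and then $b_{-i}\circ a_i$ lies in $J$. Thus $b_0\circ a_0$ induces the identity of $t(F)$. By symmetry $a_0$ induces an isomorphism $t(F)\simeq t(F')$.

For the other summands we pass to numerical motives, which form a semisimple category \cite{Jannsen}. Let $S$ be an irreducible Artin motive or $h_1$ of a simple abelian variety. Then $\End(S)$ is a division algebra. Hence $S$ remains simple modulo numerical equivalence, and twists of two such motives become isomorphic only if they were already isomorphic. The number
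$$
m_S(M)=\sum_i\dim_\Q\Hom_{\mathrm{num}}(S(i),M)
$$
is finite, additive in $M$, and invariant under ungraded isomorphisms. Subtract $m_S(t(F))=m_S(t(F'))$ from $m_S(M(F))=m_S(M(F'))$. Letting $S$ vary, we find that the Artin motives $N$ of $F$ and $F'$ are isomorphic and that $\Alb F$ and $\Alb F'$ are isogenous. So $M(F)\simeq M(F')$.

For $d=1$ the same count applies to $M(F)=\one\oplus h_1(A)\oplus\one(1)$. For $d=0$ there is nothing to prove.
\end{proof}

\subsection{Proof of \ref{T:corr}}
By \ref{P:generic} and \ref{L:surfaces} there are mutually inverse correspondences in $\CH_d(F\times_KF')$ and $\CH_d(F'\times_KF)$. After shrinking $B$ they extend to classes
$$
\alpha^\circ\in\CH_n(X^\circ\times_BY^\circ),\qquad \beta^\circ\in\CH_n(Y^\circ\times_BX^\circ)
$$
whose two compositions relative to $B$ are the diagonals. Put $D=X\setminus X^\circ$ and $D'=Y\setminus Y^\circ$. Since $f$ and $g$ are proper, $X^\circ\times_BY^\circ$ is closed in both $X^\circ\times Y$ and $X\times Y^\circ$. Therefore
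$$
W=(X^\circ\times_BY^\circ)\cup(D\times D')
$$
is closed in $X\times Y$. Let $W'\subset Y\times X$ be its transpose, and let
$$
W''=(X^\circ\times_BX^\circ)\cup(D\times D),
$$
a closed subset of $X\times X$ containing the diagonal. Taking closures of cycles, extend $\alpha^\circ$ and $\beta^\circ$ to classes $\alpha\in\CH_n(W)$ and $\beta\in\CH_n(W')$.

The projection $\pi\colon W\times_YW'\to X\times X$ has image in $W''$. The composition $\beta\circ\alpha$ is thus represented by the class
$$
\pi_*\Delta_Y^!(\alpha\times\beta)\in\CH_n(W''),
$$
where $\Delta_Y^!$ is the refined Gysin map. The preimage under $\pi$ of the open subset $X^\circ\times_BX^\circ\subset W''$ is $X^\circ\times_BY^\circ\times_BX^\circ$. The diagonal of $Y^\circ$ factors through the regular embeddings
$$
Y^\circ\to Y^\circ\times_BY^\circ\to Y^\circ\times Y^\circ .
$$
By functoriality of Gysin maps \cite[6.5]{Fulton}, our class restricts on $X^\circ\times_BX^\circ$ to the composition of $\alpha^\circ$ and $\beta^\circ$ relative to $B$ (compare \cite[\S 2]{CH}), which is the diagonal. The localization sequence for $D\times D\subset W''$ now shows that $\beta\circ\alpha-\Delta_X$ is supported on $D\times D$. The other composition is treated in the same way. \qed

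\subsection{Proof of \ref{C:CH0}}
Take $B$ as in \ref{T:fibration}. A numerically trivial line bundle on a smooth connected projective variety has at most a one-dimensional space of sections. So for every integer $m$ the rational map given by $|mK_X|$ is constant on a general fiber of $f$, and hence $\dim B\geq n-2$. Let $\alpha$ and $\beta$ be as in \ref{T:corr}. Every zero-cycle on $X$ can be moved off $D$, so a correspondence supported on $D\times D$ acts as zero on $\CH_0(X)$. The same holds on $Y$. Thus $\alpha_*$ and $\beta_*$ are mutually inverse on zero-cycles. \qed

\subsection{Proof of \ref{T:main} when $K_X\not\equiv 0$}\label{SS:nontrivial}
Take $B$ as in \ref{T:fibration}. If $B$ were a point then $X^\circ$ would be proper, hence equal to $X$, and $K_X$ would be numerically trivial. So $\dim B\geq 1=n-2$, and $M(X)\simeq M(Y)$ by \ref{T:corr} and \ref{C:criterion}. \qed

\section{Numerically trivial canonical class}\label{S:trivial}

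Throughout this section $n=3$ and $K_X\equiv 0$. Then $K_Y\equiv 0$ by \eqref{E:degree}. Both canonical bundles are torsion \cite{Beauville83}. By \ref{L:Hodge}, $X$ and $Y$ have the same irregularity, which we denote by $r$.

\subsection{The Albanese decomposition}\label{SS:albanese}
Assume that $r>0$, and put $A=\Aut^0(X)$. Holomorphic vector fields and $1$-forms on $X$ are parallel for a Ricci-flat K\"ahler metric \cite{Beauville83}. Hence the pairing between them is perfect, and the natural homomorphism $A\to\Alb X$ is an isogeny. In particular $A$ is an abelian variety.

The Albanese morphism is $A$-equivariant, and so it is smooth and surjective. Its fibers are connected: its Stein factorization is an \'etale cover of $\Alb X$, which is trivial by the universal property. Let $F$ now denote the fiber over $0$, and let $G$ be the kernel of $A\to\Alb X$. The action map
$$
\nu_X\colon A\times F\to X
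$$
is a Galois \'etale cover with group $G$, and $G$ acts on the first factor by translations.

For a torsion point $a\in A$ we have $[a]=[0]$ in $\CH_0(A)$, because pushforward by a nonzero multiplication map is bijective on $\CH_0(A)$ \cite{Beauville86}. Translation by $a$ therefore acts trivially on $M(A)$. It follows that isogenous abelian varieties have isomorphic motives, and that
\begin{equation}\label{E:product}
M(X)\simeq M(A)\otimes N,\qquad N=M(F)^G .
\end{equation}
Define $A'$, $F'$, $G'$, $\nu_Y$, and $N'$ in the same way for $Y$.

\begin{lem}\label{L:reduce}
If $N$ and $N'$ are isomorphic modulo curves then $M(X)\simeq M(Y)$.
\end{lem}

\begin{proof}
By \ref{L:Hodge} the abelian varieties $A$ and $A'$ are isogenous, so $M(A)\simeq M(A')$. The K\"unneth formula gives
$$
H_k(X)\simeq H_k(N)\oplus\bigoplus_{j\geq 1}H_j(A)\otimes H_{k-j}(N),
$$
and similarly for $Y$. By \ref{L:Hodge}, semisimplicity, and induction on $k$, the realizations of $N$ and $N'$ are isomorphic. So $N\simeq N'$ by \ref{P:cancel}, and we conclude by \eqref{E:product}.
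\end{proof}

If $r\geq 2$ then $F$ and $F'$ have dimension at most one. The motives $N$ and $N'$ are then small, and \ref{L:reduce} applies.

\begin{pg}\label{P:Rouquier}
Suppose that $r=1$. Then $A$ and $A'$ are elliptic curves, and $F$ and $F'$ are surfaces. By Rouquier's theorem \cite[4.18]{Rouquier}, conjugation by $\Phi$ induces an isomorphism of algebraic groups
$$
\tau\colon R=A\times\Pic^0X\longrightarrow A'\times\Pic^0Y .
$$
In terms of kernels, if $\tau(a,L)=(a',L')$ then
\begin{equation}\label{E:Rouquier}
(a\times a')^*P\simeq P\otimes(L^{-1}\boxtimes L').
\end{equation}

Suppose first that $\tau$ maps $\Pic^0X$ into $\Pic^0Y$, and hence onto it. In this situation Lieblich and Olsson \cite[4.8, 4.12]{LO} construct an isomorphism between the Albanese varieties, regarded as torsors, such that each $P_x$ is supported on the Albanese fiber of $Y$ corresponding to that of $x$. Thus $P$ is supported over the curve $\Alb X$ in the sense of \ref{P:def}. Then $M(X)\simeq M(Y)$ by \ref{T:corr} and \ref{C:criterion}.

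In the remaining case the homomorphism $\Pic^0X\to A'$ induced by $\tau$ is nonzero, and hence surjective. The map
$$
\pi\colon R\to A\times A',\qquad (a,L)\mapsto(a,a')
$$
is then an isogeny of abelian surfaces. We show that the kernel splits off its abelian directions.
\end{pg}

\begin{lem}\label{L:tensor}
Assume that $\pi$ is an isogeny. Under the identifications \eqref{E:product} we have $v(P)=\xi\otimes\zeta$ and $v(Q)=\xi'\otimes\zeta'$ for ungraded morphisms
$$
\xi\colon M(A)\to M(A'),\quad \zeta\colon N\to N',\quad \xi'\colon M(A')\to M(A),\quad \zeta'\colon N'\to N .
$$
\end{lem}

\begin{proof}
Let $m\colon R\times X\times Y\to X\times Y$ be the action of $R$ through $\pi$. Let $\mathcal{L}$ be the line bundle on $R\times X\times Y$ with fiber $L^{-1}\boxtimes L'$ over $(a,L)$, obtained by pulling back the normalized Poincar\'e bundles along the Albanese morphisms. It is trivial on $R\times F\times F'$. By \eqref{E:Rouquier} the perfect complexes
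$$
\mathcal{P}_1=m^*P,\qquad \mathcal{P}_2=\mathrm{pr}_{X\times Y}^*P\otimes\mathcal{L}
$$
are isomorphic over each closed point of $R$.

Since $\Phi$ is an equivalence, $\Ext^i(P,P)=\Ext^i(\cO_{\Delta_X},\cO_{\Delta_X})$. This group is $0$ for $i<0$ and $\C$ for $i=0$. The perfect complex $\mathrm{pr}_{R*}\mathcal{H}om(\mathcal{P}_2,\mathcal{P}_1)$ is therefore locally a complex of vector bundles in degrees $\geq 0$ whose first differential has a one-dimensional kernel at every point. As $R$ is reduced, its $0$-th cohomology sheaf is a line bundle $\Lambda$ whose formation commutes with base change. The evaluation map $\mathrm{pr}_R^*\Lambda\otimes\mathcal{P}_2\to\mathcal{P}_1$ is an isomorphism over each closed point, and so it is an isomorphism.

Restrict to $R\times F\times F'$, and write
$$
\nu=\nu_X\times\nu_Y\colon (A\times A')\times(F\times F')\to X\times Y .
$$
We obtain
$$
(\pi\times\id)^*\nu^*P\simeq\Lambda\boxtimes P_0,\qquad P_0=P|_{F\times F'} .
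$$
Take Chern characters and push forward along $\pi\times\id$. Since $\nu$ is \'etale and abelian varieties have trivial Todd class, the result is
$$
\deg(\pi)\cdot\nu^*v(P)=\pi_*\ch(\Lambda)\times v(P_0).
$$
Under \eqref{E:product}, the morphism $v(P)$ is obtained from a rational multiple of $\nu^*v(P)$ by composing with the projectors $\id\otimes e$ and $\id\otimes e'$, where $e$ and $e'$ are the averages over $G$ and $G'$. So $v(P)$ has the stated form. The same computation applies to $P^\vee$, and $\ch(Q)=-\ch(P^\vee)$ because $\omega_X$ is torsion.
\end{proof}

\subsection{Proof of \ref{T:main} (a)}
By \ref{SS:nontrivial}, \ref{L:reduce}, and \ref{P:Rouquier}, only the case in which $r=1$ and $\pi$ is an isogeny remains. By \ref{L:tensor},
$$
(\xi'\xi)\otimes(\zeta'\zeta)=\id_{M(A)}\otimes\id_N .
$$
On the first factor, compose with the inclusion and the projection of the summand $\one\subset M(A)$. Every ungraded endomorphism of $\one$ is a scalar, so $c\,\zeta'\zeta=\id_N$ for some $c\in\Q$. Likewise $c'\zeta\zeta'=\id_{N'}$ for some $c'\in\Q$.

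For $i\neq 0$ the components $\zeta_i$ and $\zeta'_i$ are cycles of dimension $0$, $1$, $3$, or $4$ on a product of two surfaces. All such cycles are negligible by \ref{L:negligible}. Hence $\zeta_0\colon N\to N'$ has both a left and a right inverse modulo curves. By \ref{L:reduce} we get $M(X)\simeq M(Y)$. \qed

\subsection{Proof of \ref{T:main} (b)}
By (a) we may assume that $X$ and $Y$ are Calabi--Yau. Riemann--Roch gives
$$
0=\chi(\cO_X)=1+h^{2,0}(X)-h^{3,0}(X).
$$
Since $h^{3,0}(X)\leq 1$, it follows that $h^{2,0}(X)=0$. So $H^2(X,\Q)$ is spanned by divisors, and by hard Lefschetz $H^4(X,\Q)$ is spanned by curves. Dual bases of these two spaces, together with a point, give a decomposition
$$
M(X)=\one\oplus\one(1)^{\oplus b_2}\oplus M_3(X)\oplus\one(2)^{\oplus b_2}\oplus\one(3),
$$
where $M_3(X)$ has realization $H_3(X,\Q)$. There is a decomposition of $M(Y)$ of the same form, with the same $b_2$ by \ref{L:Hodge}.

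Put $a=v(P)$ and $b=v(Q)$. All odd homology of $X$ and $Y$ lies in degree $3$, so $a_i$ and $b_i$ act as zero on it for $i\neq 0$. Thus $a_0$ and $b_0$ are mutually inverse on $H_3$. They induce inverse isomorphisms between $M_3(X)$ and $M_3(Y)$ modulo homological equivalence. \qed

\begin{prop}\label{P:CY}
Let $X$ and $Y$ be derived equivalent Calabi--Yau threefolds. Then $M(X)\simeq M(Y)$ in each of the following cases:
\begin{enumerate}
\item[(i)] $P$ is supported over a variety of positive dimension.
\item[(ii)] $M(X)$ is finite-dimensional in the sense of Kimura.
\item[(iii)] The class $\ch_2(P_x)\in\CH^2(Y)$ is independent of $x\in X$.
\end{enumerate}
\end{prop}

\begin{proof}
Case (i) follows from \ref{T:corr} and \ref{C:criterion}.

In case (ii) the motive $M(Y)$ is also finite-dimensional, being a summand of a sum of twists of $M(X)$. Homologically trivial endomorphisms of finite-dimensional motives are nilpotent \cite{Kimura}. So any lift of the isomorphism in \ref{T:main} (b) is an isomorphism of Chow motives.

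In case (iii) let $z$ be the common value. By the argument of Bloch and Srinivas \cite{BS}, the $4$-cycle $\ch_2(P)-X\times z$ is supported on $D\times Y$ for some divisor $D\subset X$. So $\ch_2(P)$ and its transpose are negligible by \ref{L:negligible}. Put $a=v(P)$ and $b=v(Q)$. The components $a_1$ and $b_1$ agree with $\ch_2(P)$ and minus its transpose up to exterior products, and so they are negligible. The components $a_i$ and $b_i$ with $i\geq 2$ have dimension at least $5$, and they are negligible too. Every term with $i\neq 0$ in
$$
\Delta_X=\sum_ib_{-i}\circ a_i,\qquad \Delta_Y=\sum_ia_{-i}\circ b_i
$$
has a factor of positive index. Hence $a_0$ is an isomorphism modulo curves, and we conclude by \ref{P:cancel} and \ref{L:Hodge}.
\end{proof}

\begin{remark}
The differences $\ch_2(P_x)-\ch_2(P_{x'})$ are algebraically trivial. They have zero Abel--Jacobi invariant because $\Alb X=0$. Since $h^{2,0}(Y)=0$, the Bloch--Beilinson conjectures predict that such cycles vanish, so that (iii) always holds. We are not able to prove this.
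\end{remark}

\begin{thebibliography}{99}

\bibitem{ACV}
J.~Achter, S.~Casalaina-Martin, and C.~Vial, \emph{Derived equivalent threefolds, algebraic representatives, and the coniveau filtration}, Math. Proc. Cambridge Philos. Soc. \textbf{167} (2019), 123--131.

\bibitem{Andre}
Y.~Andr\'e, \emph{Une introduction aux motifs}, Panoramas et Synth\`eses, vol.~17, Soci\'et\'e Math\'ematique de France, 2004.

\bibitem{Beauville83}
A.~Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. \textbf{18} (1983), 755--782.

\bibitem{Beauville86}
A.~Beauville, \emph{Sur l'anneau de Chow d'une vari\'et\'e ab\'elienne}, Math. Ann. \textbf{273} (1986), 647--651.

\bibitem{BS}
S.~Bloch and V.~Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem{Campana}
F.~Campana, \emph{Cor\'eduction alg\'ebrique d'un espace analytique faiblement k\"ahl\'erien compact}, Invent. Math. \textbf{63} (1981), 187--223.

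\bibitem{CH}
A.~Corti and M.~Hanamura, \emph{Motivic decomposition and intersection Chow groups, I}, Duke Math. J. \textbf{103} (2000), 459--522.

\bibitem{FV}
L.~Fu and C.~Vial, \emph{A motivic global Torelli theorem for isogenous K3 surfaces}, Adv. Math. \textbf{383} (2021), 107674.

\bibitem{Fulton}
W.~Fulton, \emph{Intersection theory}, second ed., Springer, 1998.

\bibitem{HuyFM}
D.~Huybrechts, \emph{Fourier--Mukai transforms in algebraic geometry}, Oxford University Press, 2006.

\bibitem{HuyK3}
D.~Huybrechts, \emph{Motives of derived equivalent K3 surfaces}, Abh. Math. Semin. Univ. Hambg. \textbf{88} (2018), 201--207.

\bibitem{Jannsen}
U.~Jannsen, \emph{Motives, numerical equivalence, and semi-simplicity}, Invent. Math. \textbf{107} (1992), 447--452.

\bibitem{KMP}
B.~Kahn, J.~Murre, and C.~Pedrini, \emph{On the transcendental part of the motive of a surface}, Algebraic cycles and motives, vol.~2, London Math. Soc. Lecture Note Ser., vol.~344, Cambridge University Press, 2007, pp.~143--202.

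\bibitem{Kawamata}
Y.~Kawamata, \emph{$D$-equivalence and $K$-equivalence}, J. Differential Geom. \textbf{61} (2002), 147--171.

\bibitem{Kimura}
S.-I.~Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. \textbf{331} (2005), 173--201.

\bibitem{Kollar}
J.~Koll\'ar, \emph{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem{LO}
M.~Lieblich and M.~Olsson, \emph{Derived equivalences over base schemes and support of complexes}, arXiv preprint, 2022.

\bibitem{MTY}
S.~Ma, Y.~Tu, and S.~Yang, \emph{On a conjecture of Orlov}, arXiv:2612.33890, 2026.

\bibitem{Orlov}
D.~Orlov, \emph{Derived categories of coherent sheaves and motives}, Russian Math. Surveys \textbf{60} (2005), 1242--1244; arXiv:math/0512620.

\bibitem{PS}
M.~Popa and C.~Schnell, \emph{Derived invariance of the number of holomorphic 1-forms and vector fields}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{44} (2011), 527--536.

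\bibitem{Rouquier}
R.~Rouquier, \emph{Automorphismes, graduations et cat\'egories triangul\'ees}, J. Inst. Math. Jussieu \textbf{10} (2011), 713--751.

\bibitem{Toda}
Y.~Toda, \emph{Fourier--Mukai transforms and canonical divisors}, Compos. Math. \textbf{142} (2006), 962--982.

\end{thebibliography}

\end{document}
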